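\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\zn}{\underline{z}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diam}{diam}

\title{Resultants and Mahler measures in multiple variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an arithmetic B\'ezout inequality for Mahler measures with no additive error term. If $P$ and $Q$ are coprime integer polynomials without binomial factors over $\overline\Q$, of degrees $d$ and $e$ in the eliminated variable, then $m(\Res(P,Q))\le C\,(e\,m(P)+d\,m(Q))$ for an absolute constant $C$. The univariate analogue, for non-cyclotomic polynomials, would solve Lehmer's problem. The proof uses the arithmetic Hodge index theorem to show that the roots of such polynomials equidistribute without the usual logarithmic loss in the degree. We deduce that an irreducible polynomial in at least two essential variables, of bounded Mahler measure, is determined by its reduction modulo one fixed integer, whatever its degree.
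\end{abstract}

\section{Introduction}

Let $f,g\in\Z[z]$ be coprime polynomials of degrees $d$ and $e$. Their resultant is a non-zero integer, and its expression in terms of the roots gives:
\begin{equation}\label{eq:trivial}
\log|\Res(f,g)|\le e\,m(f)+d\,m(g)+de\log 2,
\end{equation}
where $m$ is the logarithmic Mahler measure. Lehmer \cite{Leh} asked whether $m(f)$ can be positive and arbitrarily small. Partial answers, such as Dobrowolski's \cite{Dob}, play divisibility properties of resultants against refinements of \eqref{eq:trivial}, and they are limited by what remains of its last term. Indeed, $\Res(f(z),f(-z))$ is divisible by $2^d$. So a bound of the shape $C(e\,m(f)+d\,m(g))$, for irreducible non-cyclotomic $f$ and $g$, would settle the question at once.

The Mahler measure $m(P)$ of a Laurent polynomial in $n$ variables is the mean of $\log|P|$ on the unit torus. Boyd \cite{Boy} conjectured that the Mahler measures of all integer Laurent polynomials form a closed set. Convergent sequences in this set come from monomial substitutions $P_A$ in a fixed polynomial $P$, by the theorem of Boyd and Lawton \cite{Law} and its multivariate extension by Brunault, Guilloux, Mehrabdollahei and Pengo \cite{BGMP}. Smyth \cite{Smy} showed that each such family gives a closed set. Within one family the length $L_1$ (the sum of the moduli of the coefficients) is bounded, and this controls many other quantities. For instance, Hadamard's inequality yields:
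\begin{equation}\label{eq:Hadamard}
m(\Res(P,Q))\le e\log L_1(P)+d\log L_1(Q),
\end{equation}
where the resultant and the degrees $d,e$ are taken with respect to the last variable. A basic obstacle to Boyd's conjecture is that the Mahler measure alone does not seem to give any such control. Estimates in terms of $m(P)$ usually lose a quantity which grows with the degree.

The purpose of this paper is to show that this loss disappears as soon as there are two essential variables. We call a non-zero Laurent polynomial \emph{binomial-free} if it has no factor $\zn^v-c$ with $v\in\Z^n\setminus\{0\}$ and $c\in\C^\times$. A polynomial irreducible over $\Q$ is binomial-free exactly when its Newton polytope has dimension at least two.

\begin{theorem}\label{thm:intro}
There is an absolute constant $C$ with the following property. Let $n\ge2$, and let $P,Q\in\Z[z_1^{\pm1},\dots,z_n^{\pm1}]$ be coprime and binomial-free, of degrees $d,e\ge1$ in $z_n$. Then:
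\[
m(\Res(P,Q))\le C\,\bigl(e\,m(P)+d\,m(Q)\bigr).
\]
\end{theorem}

The same inequality holds for normalised heights over $\overline\Q$ (see Theorem~\ref{thm:bezout}). In Section~\ref{sec:consequences} we obtain the following consequences, where $M(P):=e^{m(P)}$.

\begin{corollary}\label{cor:intro}
There are absolute constants $C,c>0$ such that every irreducible $P\in\Z[z_1^{\pm1},\dots,z_n^{\pm1}]$ whose Newton polytope has dimension at least two has the following properties.
\begin{enumerate}
\item If $Q$ is another such polynomial, coprime to $P$, and $P\equiv Q\pmod q$, then $q\le (M(P)M(Q))^C$.
\item We have $m(P)\ge c$.
\item If $P$ has degree $d\ge1$ in $z_n$, it has a non-zero multiple with integer coefficients of modulus at most $M(P)^C$, and of degree less than $2d$ in $z_n$.
\end{enumerate}
\end{corollary}

These results come from an equidistribution theorem. In Section~\ref{not:energy} we attach to $P$ an \emph{energy} $\cE(P)$. It measures, over all scales, how far the roots of $P$ in $z_n$ are from being uniformly distributed on the unit circle. Let $h(P)$ denote the normalised height, which equals $m(P)$ when $P$ has coprime integer coefficients.

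\begin{theorem}\label{thm:energy}
There is an absolute constant $C$ such that $\cE(P)\le C\,h(P)$ for every $n\ge2$ and every binomial-free $P\in\overline\Q[z_1^{\pm1},\dots,z_n^{\pm1}]$.
\end{theorem}

The main case is that of an irreducible plane curve, which occupies Section~\ref{sec:curves}. Every rational direction $\xi$ gives a distribution of roots on the curve. On the one hand, the arithmetic Hodge index theorem forces these distributions to be close to each other. On the other hand, their Fourier coefficients are those of the single function $\log|P|$, multiplied by the different symbols $|k\cdot\xi|$. So they can only be close to each other if they are all close to uniform. We make this quantitative with a test function built from $\log|P|$ itself, truncated at every scale. The case of $n$ variables then follows from the limit theorem of \cite{BGMP}.

We prove neither Boyd's conjecture nor Lehmer's. Section~\ref{sec:discussion} discusses the hypotheses and what remains open.

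\subsection{Historical remarks}

Arithmetic B\'ezout theorems for projective heights are due to Philippon \cite{Phi} and to Bost, Gillet and Soul\'e \cite{BGS}. For the canonical heights of toric varieties, Maillot \cite[Corollaire~8.2.3]{Mai} proved an inequality in which each Mahler measure is increased by a constant depending on the Newton polytope. Mart\'inez and Sombra \cite{MS} proved a more general and sharper inequality, which is expressed in terms of the coefficients, as in \eqref{eq:Hadamard}. These are the closest predecessors of Theorem~\ref{thm:intro}. They apply to any number of arbitrary polynomials, but do not give a bound proportional to the Mahler measures. For example, the polynomials $\sum_{i+j\le d}z_1^iz_2^j$ studied in \cite{BGMP} have bounded Mahler measure and length about $d^2/2$.

The by-product Corollary~\ref{cor:intro}(2) should be compared with the bounds of Amoroso and David \cite{AD00,AD03} and of Amoroso and Viada \cite{AV}, which lose a power of the logarithm of the degree. Amoroso \cite{Amo} obtained an absolute bound when the degree is at most doubly exponential in the dimension. Multiples with small coefficients are classically obtained from Siegel's lemma \cite{BV}, and Corollary~\ref{cor:intro}(3) follows that method.

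The use of the Hodge index theorem for curves of small height in tori goes back to Zhang \cite{Zha}. Perturbing the metric by a test function is the method of Szpiro, Ullmo and Zhang \cite{SUZ}. The link between heights, resultants and Dirichlet energy is central to the work of Favre and Rivera-Letelier \cite{FRL} and of Petsche, Szpiro and Tucker \cite{PST}. Proposition~\ref{prop:hodge} is a direct instance of these ideas. Our contribution is the passage from that inequality to estimates which are uniform in the degree.

\section{Notation and conventions}

\subsection{Generalities}

We write $\zn=(z_1,\dots,z_n)$, and we denote by $\mu_n$ the Haar probability measure of the unit torus $\T^n$. The notation $X\ll Y$ means that $X\le CY$ for an \emph{absolute} constant $C$, and $X\asymp Y$ means that $X\ll Y\ll X$. For $1\le p\le2$, we put:
\[
\Psi_p(a):=(1+a^2)^{p/2}-1\asymp\min(a^2,|a|^p)\qquad(a\in\R).
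\]
This function is even and convex, and $\Psi_p(ca)\ll\max(c^p,c^2)\,\Psi_p(a)$ for $c>0$.

\subsection{Polynomials}

Let $P$ be a non-zero Laurent polynomial. We denote by $N_P$ its Newton polytope, and by $\diam(P)$ the diameter of $N_P$ for the $\ell^\infty$-norm. The \emph{degree} of $P$ in $z_n$ is the difference between the extreme exponents of $z_n$. To form a resultant, we first multiply by a power of $z_n$ so that the lowest exponent is zero. Recall that every vertex coefficient $c$ of $P$ satisfies $\log|c|\le m(P)$.

For an integer matrix $A$ with $n$ columns, $P_A$ is obtained by replacing each exponent $v$ of $P$ by $Av$. We let $\rho(A)$ be the least $\ell^\infty$-norm of a non-zero integer vector in $\ker A$.

\subsection{Heights}

Suppose that $P$ has coefficients in a number field $K$, and let $\Sigma$ be the set of embeddings $\sigma\colon K\to\C$. Let $\mathfrak c_P$ be the fractional ideal generated by the coefficients of $P$. The \emph{normalised height} of $P$ is:
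\[
h(P):=\frac1{[K:\Q]}\Bigl(\sum_{\sigma\in\Sigma}m(P^\sigma)-\log N(\mathfrak c_P)\Bigr).
\]
It does not depend on $K$. It is additive on products, by Gauss's lemma, and non-negative, as one sees from a vertex coefficient.

\subsection{Energy}\label{not:energy}

For $\alpha\in\C^\times$, put $\alpha^\flat:=\alpha$ if $|\alpha|\le1$, and $\alpha^\flat:=1/\overline\alpha$ otherwise. Let $f\in\C[z^{\pm1}]$ have degree $d\ge1$ and roots $\alpha_1,\dots,\alpha_d\in\C^\times$. For $t>0$ and $z\in\T^1$, we define:
\[
p_f(t,z):=\frac1d\sum_{j=1}^d\frac{1-|e^{-t}\alpha_j^\flat|^2}{|z-e^{-t}\alpha_j^\flat|^2},
\qquad
\cE(f):=d\int_0^\infty\!\!\int_{\T^1}\Psi_1\bigl(p_f(t,z)-1\bigr)\,d\mu_1(z)\,dt.
\]
Thus $p_f(t,\cdot)$ is a probability density, which describes the roots of $f$ at scale $t$. We put $\cE(f):=0$ if $d=0$. By convexity, $\cE(fg)\le\cE(f)+\cE(g)$.

For $P\in K[\zn^{\pm1}]$ with $n\ge2$, we define:
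\[
\cE(P):=\frac1{[K:\Q]}\sum_{\sigma\in\Sigma}\int_{\T^{n-1}}\cE\bigl(P^\sigma(x,\cdot)\bigr)\,d\mu_{n-1}(x).
\]
We set the integrand equal to zero on the closed null set where an extreme coefficient of $P^\sigma(x,\cdot)$ vanishes. By Fatou's lemma, it is then lower semicontinuous in $x$. Again $\cE(PQ)\le\cE(P)+\cE(Q)$.

\section{Resultants and energy in one variable}

This section explains how the energy controls resultants and Toeplitz determinants.

\begin{lemma}\label{lem:univariate}
Let $f,g\in\C[z]$ have degrees $d,e\ge1$ and non-zero constant terms. Let $T(f)$ be the Gram matrix of $f,zf,\dots,z^{d-1}f$ in $L^2(\mu_1)$. Then, for an absolute constant $C$:
\begin{align}
\log|\Res(f,g)|&\le e\,\bigl(m(f)+C\,\cE(f)\bigr)+d\,\bigl(m(g)+C\,\cE(g)\bigr),\label{eq:res1}\\
\log\det T(f)&\le 2d\,m(f)+Cd\,\bigl(\cE(f)+1\bigr).\label{eq:toeplitz}
\end{align}
\end{lemma}

\begin{proof}
Let $\alpha_i$ and $\beta_j$ be the roots of $f$ and $g$. Expanding the Poisson kernels in Fourier series, we get for every $\varepsilon>0$:
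\begin{equation}\label{eq:mutual}
\sum_{i,j}\log\bigl|1-e^{-2\varepsilon}\alpha_i^\flat\overline{\beta_j^\flat}\bigr|
=-de\int_\varepsilon^\infty\!\!\int_{\T^1}(p_f-1)(p_g-1)\,d\mu_1\,dt.
\end{equation}
Moreover, $|\alpha-\beta|\le\max(1,|\alpha|)\max(1,|\beta|)\,|1-\alpha^\flat\overline{\beta^\flat}|$ for all $\alpha,\beta\in\C^\times$. Hence:
\begin{equation}\label{eq:resintegral}
\log|\Res(f,g)|\le e\,m(f)+d\,m(g)-de\lim_{\varepsilon\to0}\int_\varepsilon^\infty\!\!\int_{\T^1}(p_f-1)(p_g-1)\,d\mu_1\,dt.
\end{equation}
If $a,b\ge-1$ and $ab<0$, then one of $a,b$ has modulus at most $1$. It follows that:
\begin{equation}\label{eq:ab}
-2ab\le\min(a^2,2|a|)+\min(b^2,2|b|)\qquad(a,b\ge-1).
\end{equation}
Taking $a=p_f-1$ and $b=p_g-1$, we obtain \eqref{eq:res1}.

For \eqref{eq:toeplitz}, we use Heine's formula:
\[
\det T(f)=\frac1{d!}\int_{\T^d}\prod_{i\ne j}|\beta_i-\beta_j|\prod_j|f(\beta_j)|^2\,d\mu_d(\beta).
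\]
Fix $\beta\in\T^d$, put $g:=\prod_j(z-\beta_j)$, and let $I:=d^2\int_{1/d}^\infty\int_{\T^1}(p_g-1)^2$. We have $|1-z|\le e^{\varepsilon}|1-e^{-2\varepsilon}z|$ on $\T^1$. So \eqref{eq:mutual}, applied to the pair $(g,g)$ with $\varepsilon=1/d$, gives:
\[
\sum_{i\ne j}\log|\beta_i-\beta_j|\le d\log d+O(d)-I.
\]
In \eqref{eq:resintegral}, we bound the range $t\le1/d$ by $-\int(p_f-1)(p_g-1)=1-\int p_fp_g\le1$, and the range $t\ge1/d$ by \eqref{eq:ab}. This gives:
\[
2\sum_j\log|f(\beta_j)|\le2d\,m(f)+2d+O(d\,\cE(f))+I.
\]
We add the last two inequalities, and use $\log d!\ge d\log d-d$.
\end{proof}

\section{The energy of a plane curve}\label{sec:curves}

This section is devoted to the main case of Theorem~\ref{thm:energy}.

\begin{theorem}\label{thm:curves}
Let $K$ be a number field, and let $P\in K[z_1^{\pm1},z_2^{\pm1}]$ be absolutely irreducible, with $\dim N_P=2$. Then $\cE(P)\ll h(P)$.
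\end{theorem}

We fix such a polynomial $P$. We write $h:=h(P)$, and we let $d$ be the degree of $P$ in $z_2$.

\subsection{Adapted coordinates and Poisson kernels}

The width $\omega(\xi):=\max_{v\in N_P}v\cdot\xi-\min_{v\in N_P}v\cdot\xi$ is a norm on $\R^2$, whose unit ball is a rational polygon. Put $e_2:=(0,1/d)$, and let $e_1$ be a vertex of this ball which maximises $|\det(e_1,e_2)|$. If $\xi=\xi_1e_1+\xi_2e_2$, then $|\xi_1|\le\omega(\xi)$ by maximality, and so $|\xi_2|\le2\omega(\xi)$.

From now on, unless we say otherwise, \emph{coordinates, lengths, determinants and derivatives refer to the basis $(e_1,e_2)$, declared orthonormal}. This normalisation is what makes all the constants absolute. We have $\omega(e_1)=\omega(e_2)=1$, and:
\begin{equation}\label{eq:round}
|\xi|/3\le\omega(\xi)\le2|\xi|.
\end{equation}

Let $G$ be the quotient of $\R^2$ by the original lattice $2\pi\Z^2$. We give $Y:=\Sigma\times G$ its uniform probability measure, and we omit $\sigma\in\Sigma$ from the notation when possible. Functions on $Y$, $\R\times Y$ and $\R^2\times Y$ are identified with distributions by means of this measure and of Lebesgue measure. With the exponential taken in the original coordinates, we put:
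\[
U(r,\theta):=\log|P^\sigma(e^{r+i\theta})|\quad\text{on }\R^2\times Y,\qquad u:=U(0,\cdot).
\]

For a function $a(k)$ of the frequency, $a(D)$ denotes the Fourier multiplier on $Y$ which sends $e^{ik\cdot\theta}$ to $a(k)e^{ik\cdot\theta}$. We shall use the Poisson operators:
\[
\Pi^\xi_s:=e^{-s|D\cdot\xi|}\quad(s\ge0),\qquad\Phi_t:=\Pi_t^{e_1}\Pi_t^{e_2}\quad(t>0).
\]
The first averages the translations by $x\xi$ against the Cauchy law $s\,dx/(\pi(s^2+x^2))$. The following facts are read off from this kernel. Here $\phi$ is a non-negative function or measure.
\begin{itemize}
\item[(P1)] $\Pi^\xi_s\phi\le\max(s/s',s'/s)\,\Pi^\xi_{s'}\phi$ for $s,s'>0$.
\item[(P2)] $\bigl||D\cdot\xi|\,\Pi^\xi_s\phi\bigr|\le s^{-1}\Pi_s^\xi\phi$ for $s>0$.
\item[(P3)] $\Phi_t\phi(\theta+x)\asymp\Phi_t\phi(\theta)$ for $|x|\le t$. Hence $\Phi_t\phi\ll\Pi^\xi_s\Phi_t\phi$ if $|\xi|\le1$ and $0\le s\le t$.
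\item[(P4)] If $a$ lies in a fixed bounded subset of the Schwartz space, then $|a(tD)\psi|\ll\Phi_t|\psi|$ for every function or measure $\psi$.
\end{itemize}

\subsection{The distribution of the roots in a given direction}

For a rational vector $\xi\ne0$, we consider the following distribution on $\R\times Y$:
\[
\lambda_\xi:=\bigl(\partial_s^2+(\xi\cdot\partial_\theta)^2\bigr)\,U(s\xi,\theta).
\]

\begin{lemma}\label{lem:roots}
The distribution $\lambda_\xi$ is a positive measure of mass $\omega(\xi)$, and:
\begin{equation}\label{eq:moment}
\int|s|\,d\lambda_\xi\le2h.
\end{equation}
The positive measure $\nu_\xi$ on $Y$ defined by $\nu_\xi(\psi):=\int\Pi^\xi_{|s|}\psi(\theta)\,d\lambda_\xi(s,\theta)$ satisfies:
\begin{equation}\label{eq:balayage}
\nu_\xi=\omega(\xi)-2\,|D\cdot\xi|\,u.
\end{equation}
For every $y\in\R$ and every continuous $\psi$ with $\int_Y\psi=0$, we have:
\begin{equation}\label{eq:radial}
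\int_Y\bigl(U(y\xi,\cdot)-u\bigr)\psi=\frac12\int\Bigl(\int_{|s|}^{|s-y|}\Pi_v^\xi\psi(\theta)\,dv\Bigr)d\lambda_\xi(s,\theta).
\end{equation}
Finally:
\begin{equation}\label{eq:energy}
\cE(P)=\int_0^\infty\!\!\int_Y\Psi_1\bigl(\Pi^{e_2}_\tau\nu_{e_2}-1\bigr)\,d\tau.
\end{equation}
\end{lemma}

\begin{proof}
For $c>0$, the distribution $\lambda_{c\xi}$ is $c$ times the image of $\lambda_\xi$ under $s\mapsto s/c$, and $\Pi^{c\xi}_s=\Pi^\xi_{cs}$. So all the assertions up to \eqref{eq:radial} are invariant under rescaling $\xi$. After a monomial change of variables, we may assume that $\xi=(0,1)$ in the original coordinates, which we use in this proof.

For all but finitely many $x\in\T^1$, write $P^\sigma(x,z)=a^\sigma(x)\,z^{j_0}\prod_{j=1}^{\omega(\xi)}(z-e^{s_j+i\varphi_j})$. We have:
\[
\log|e^{s+i\varphi}-e^{s_j+i\varphi_j}|=\tfrac12(s+s_j)+L(|s-s_j|,\varphi-\varphi_j),\qquad
L(v,\varphi):=\frac v2-\sum_{k\ne0}\frac{e^{-|k|v+ik\varphi}}{2|k|}.
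\]
Thus $\lambda_\xi$ is the average, over $\sigma$ and $x$, of the sum of the unit masses at the points $(s_j,\varphi_j)$. The Fourier series of $L$ gives \eqref{eq:balayage}. Since $2\,\partial_vL$ is the Poisson kernel, we also get \eqref{eq:radial}: the terms linear in $s$ do not depend on $\theta$, and so contribute nothing.

Let $a'$ be the lowest coefficient of $P$ in $z$. By Jensen's formula, $\int|s|\,d\lambda_\xi$ is the average over $\sigma$ of $2m(P^\sigma)-m(a^\sigma)-m(a'^\sigma)$. Since $\mathfrak c_a,\mathfrak c_{a'}\subseteq\mathfrak c_P$, this is at most $2h-h(a)-h(a')\le2h$.

The same description shows that $\Pi^{e_2}_\tau\nu_{e_2}$ is the function $(x,z)\mapsto p_{P^\sigma(x,\cdot)}(\tau/d,z)$, which gives \eqref{eq:energy}.
\end{proof}

Only \eqref{eq:moment} used the arithmetic of $P$. In particular, \eqref{eq:balayage} also holds for the translates of $U$ in the variable $r$.

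Let $\Delta=\Delta_1+\Delta_2$ be the Laplacian of $\R^2\times Y$, where $\Delta_j:=\partial_{r_j}^2+\partial_{\theta_j}^2$. By the Poincar\'e--Lelong formula, $\Delta U$ is a positive multiple of the area measure of the curve $P=0$. The next lemma bounds this area near the unit torus.

\begin{lemma}\label{lem:area}
Let $0<\delta\le t$, and let $\phi\ge0$ be continuous on $Y$. Then:
\[
\int_{|r|\le\delta}\Phi_t\phi(\theta)\;d(\Delta U)(r,\theta)\ll\delta\,(\nu_{e_1}+\nu_{e_2})(\Phi_t\phi).
\]
\end{lemma}

\begin{proof}
We treat $\Delta_1U$; the argument for $\Delta_2U$ is the same. By Fubini's theorem, $\Delta_1U=\int\lambda^y\,dy$, where $\lambda^y$ is the measure $\lambda_{e_1}$ attached to $U(ye_2+\cdot,\cdot)$, placed on the slice $r_2=y$. Fix $|y|\le t$, and put $\psi:=|D\cdot e_1|\Phi_t\phi$. By (P3), and by \eqref{eq:balayage} for $\lambda^y$ and $\lambda^0$:
\[
\int_{|s|\le t}\Phi_t\phi\,d\lambda^y\ll\int\Pi^{e_1}_{|s|}\Phi_t\phi\,d\lambda^y
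=\nu_{e_1}(\Phi_t\phi)-2\int_Y\bigl(U(ye_2,\cdot)-u\bigr)\psi.
\]
The function $\psi$ has mean zero, and $|\psi|\le t^{-1}\Phi_t\phi$ by (P2). If $v$ lies between $|s|$ and $|s-y|$, then $(t+v)/(t+|s|)$ lies in $[1/2,2]$. So (P1) gives $|\Pi_v^{e_2}\psi|\le2t^{-1}\Pi^{e_2}_{|s|}\Phi_t\phi$. By \eqref{eq:radial}, the last integral above has modulus at most $\nu_{e_2}(\Phi_t\phi)$. It remains to integrate over $|y|\le\delta$.
\end{proof}

\subsection{Comparison of two directions}

We now come to the only step which uses the irreducibility of $P$. For a function $w$ on $\R^2\times Y$, we write $\lambda_\xi(w):=\int w(s\xi,\theta)\,d\lambda_\xi(s,\theta)$.

\begin{proposition}\label{prop:hodge}
Let $\xi,\eta$ be linearly independent rational vectors, and let $w$ be a smooth real function with compact support on $\R^2\times Y$. Then:
\[
\Bigl(\frac{\lambda_\eta(w)}{\omega(\eta)}-\frac{\lambda_\xi(w)}{\omega(\xi)}\Bigr)^2\le\frac{2\,|\det(\xi,\eta)|}{\omega(\xi)\,\omega(\eta)}\;h\int|\nabla w|^2\,d(\Delta U).
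\]
\end{proposition}

\begin{proof}
By homogeneity, we may assume that $\xi$ and $\eta$ are primitive integer vectors in the original coordinates. Let $q$ be the index of $\Z\xi+\Z\eta$ in the original $\Z^2$. The involution $(\sigma,r,\theta)\mapsto(\overline\sigma,r,-\theta)$ preserves $U$. Averaging $w$ under it preserves the left hand side and does not increase the right hand side, so we may assume that $w$ is invariant.

Let $X$ be the smooth projective model over $K$ of the curve $P=0$, which is geometrically connected. We divide all arithmetic intersection numbers on $X$ by $[K:\Q]$. The arithmetic Hodge index theorem of Faltings and Hriljac, in the form of \cite[Theorem~1.3]{YZ}, states that $\overline M^2\le0$ for every integrable adelic line bundle $\overline M$ of degree zero on $X$.

Choose a primitive exponent $k_\xi$ with $k_\xi\cdot\xi=0$. The monomial $\zn^{k_\xi}$ defines a map $X\to\mathbf P^1$ of degree $\omega(\xi)$. Let $\overline L_\xi$ be the pull-back of $\mathcal O(1)$ with its canonical metric. Its curvature is the pull-back of $\mu_1$, which gives $\lambda_\xi$ after averaging over $\Sigma$. Define $\overline L_\eta$ in the same way. Then:
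\[
\overline L_\xi^2=\overline L_\eta^2=0,\qquad\overline L_\xi\cdot\overline L_\eta=qh.
\]
The first equalities hold because they hold on $\mathbf P^1$. For the last one, recall that on a curve $P'=0$ in $\mathbf P^1\times\mathbf P^1$, the canonically metrised bundles $\mathcal O(1,0)$ and $\mathcal O(0,1)$ have intersection number $h(P')$ (see \cite[Proposition~7.2.1]{Mai} and \cite[\S 6]{Gua}). We apply this to the push-forward of our curve under the isogeny $\pi=(\zn^{k_\xi},\zn^{k_\eta})$, which has degree $q$. Its equation satisfies $P'\circ\pi=\prod_{\zeta\in\ker\pi}P(\zeta\zn)$ up to a unit, and so $h(P')=qh$.

Let $\overline{\mathcal O}(w)$ be the trivial bundle with archimedean metric $\|1\|=e^{-w}$. Then $\overline L_\xi\cdot\overline{\mathcal O}(w)=\lambda_\xi(w)$, and likewise for $\eta$. Moreover:
\[
\overline{\mathcal O}(w)^2=-\mathcal D,\qquad\mathcal D:=\frac1{2\pi[K:\Q]}\sum_{\sigma\in\Sigma}\int_{X_\sigma(\C)}|dw|^2.
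\]
Let $\varepsilon$ denote the difference which is squared in the statement. For $c\in\R$, the Hodge index theorem applied to $\overline L_\eta/\omega(\eta)-\overline L_\xi/\omega(\xi)+\overline{\mathcal O}(cw)$ gives:
\[
-\frac{2qh}{\omega(\xi)\omega(\eta)}+2c\varepsilon-c^2\mathcal D\le0.
\]
Since $c$ is arbitrary, $\varepsilon^2\le2qh\mathcal D/(\omega(\xi)\omega(\eta))$.

The Dirichlet integral is conformally invariant, so we may compute it with our Euclidean structure. By the Poincar\'e--Lelong formula, $\Delta U$ is the area measure of the curve multiplied by $2\pi/([K:\Q]\operatorname{vol}(G))$. As $\operatorname{vol}(G)=(2\pi)^2|\det(\xi,\eta)|/q$, we get $q\mathcal D\le|\det(\xi,\eta)|\int|\nabla w|^2\,d(\Delta U)$.
\end{proof}

\subsection{A dyadic decomposition}

We first choose finitely many pairs of directions which, between them, detect every frequency. Given $k\ne0$, there are rational vectors $\xi,\eta$ of length at most $1/2$ such that:
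\begin{equation}\label{eq:cone}
0<|k\cdot\xi|<\tfrac1{20}|k||\xi|,\qquad|k\cdot\eta|>\tfrac12|k||\eta|.
\end{equation}
By compactness, there is a finite partition of unity $(\chi_j)$ on $\R^2\setminus\{0\}$, by smooth even functions homogeneous of degree zero, together with pairs $(\xi_j,\eta_j)$ satisfying \eqref{eq:cone} on the support of $\chi_j$. In the coordinates $(e_1,e_2)$, these data are fixed once and for all, independently of $P$. By \eqref{eq:balayage}:
\begin{equation}\label{eq:symbol}
\frac{\nu_{\eta_j}}{\omega(\eta_j)}-\frac{\nu_{\xi_j}}{\omega(\xi_j)}=\ell_j(D)u,\qquad
\ell_j(k):=\frac{2|k\cdot\xi_j|}{\omega(\xi_j)}-\frac{2|k\cdot\eta_j|}{\omega(\eta_j)}.
\end{equation}
On the support of $\chi_j$, the symbol $\ell_j$ is locally linear, and $|\ell_j(k)|\ge|k|/5$ by \eqref{eq:round} and \eqref{eq:cone}.

From now on, $t$ ranges over $2^{\Z}$ in all sums. Fix a smooth even real function $\beta$, supported in $1/2\le|k|\le2$, with $\sum_t\beta(tk)=1$ for $k\ne0$. The symbols $\gamma_j:=\chi_j\beta/\ell_j$ lie in a fixed bounded subset of the Schwartz space. Let $\Xi$ be the set consisting of $e_1$, $e_2$ and all the $\xi_j$, $\eta_j$. We put:
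\[
g_t:=t^{-1}\beta(tD)u,\qquad R_t:=\sum_{\xi\in\Xi}\Phi_t\nu_\xi,\qquad\cS_p:=\sum_tt\int_Y\Psi_p(g_t).
\]
One may think of $g_t$ as the slope of $u$ at scale $t$, and of $R_t$ as the density of the curve at that scale. The mean of $R_t$ is $\overline R:=\sum_{\xi\in\Xi}\omega(\xi)\asymp1$. By \eqref{eq:symbol} and (P4):
\begin{equation}\label{eq:gR}
|g_t|=\Bigl|\sum_j\gamma_j(tD)\,\ell_j(D)u\Bigr|\ll R_t.
\end{equation}
In particular $\int_Y|g_t|\ll1$. Since the frequencies of $G$ form a lattice, $g_t=0$ for large $t$. Hence $\cS_1$ is finite.

\begin{lemma}\label{lem:schur}
The following estimates hold:
\begin{equation}\label{eq:dense}
\sum_tt\int_{\{R_t\ge2\overline R\}}R_t\ll\cS_1,
\end{equation}
\begin{equation}\label{eq:fibre}
\cE(P)\ll\cS_{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
We start with a general estimate. Let $(p,\kappa)$ be $(1,2)$ or $(5/4,1)$, and let $\tau>0$. Suppose that $F_\tau=\sum_tK_{\tau,t}\,g_t$, where $K_{\tau,t}$ is the convolution with a measure of total variation $\ll\min(1,t/\tau)^\kappa$. The series converges in $L^1$. We claim that:
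\begin{equation}\label{eq:schur}
\int_Y\Psi_p(F_\tau)\ll\sum_t\frac t\tau\min\Bigl(\frac t\tau,\frac\tau t\Bigr)^{1/8}\int_Y\Psi_p(g_t).
\end{equation}
Indeed, the weights $c_t:=\min(t/\tau,\tau/t)^{1/2}$ have sum $\asymp1$. By Jensen's inequality:
\[
\int_Y\Psi_p(F_\tau)\ll\sum_tc_t\int_Y\Psi_p\bigl(c_t^{-1}\min(1,t/\tau)^\kappa g_t\bigr).
\]
For $t\ge\tau$, the resulting coefficient of $\int_Y\Psi_p(g_t)$ is $\ll(t/\tau)^{1/2}$. For $t<\tau$, it is $\ll(t/\tau)^{1/2+p(\kappa-1/2)}$, and this exponent equals $2$ or $9/8$. This proves \eqref{eq:schur}.

Fix a smooth even $\beta_0$, with compact support in $\R^2\setminus\{0\}$, equal to $1$ on the support of $\beta$. For $\xi\in\Xi$, the kernel of $t|D\cdot\xi|\beta_0(tD)$ has $L^1$-norm $\ll1$. This follows from the identity $|y|=\frac1\pi\int_\R(1-\cos xy)\,x^{-2}dx$, because the second differences of step $x$ of a Schwartz function have $L^1$-norm $\ll\min(1,x^2)$. Moreover, the kernel of $\beta_0(tD)\Phi_\tau$ has $L^1$-norm $\ll\min(1,t/\tau)^2$. This holds because $\beta_0(k)/|k|^2$ is a Schwartz function, and the Laplacian of the kernel of $\Phi_\tau$ has $L^1$-norm $\ll\tau^{-2}$. By \eqref{eq:balayage}:
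\[
R_\tau-\overline R=-2\sum_t\sum_{\xi\in\Xi}t|D\cdot\xi|\,\beta_0(tD)^2\,\Phi_\tau\,g_t.
\]
So \eqref{eq:schur} applies with $(p,\kappa)=(1,2)$. Summing over $\tau\in2^\Z$, we get $\sum_\tau\tau\int_Y\Psi_1(R_\tau-\overline R)\ll\cS_1$, which implies \eqref{eq:dense}.

Similarly, we have:
\[
\Pi_\tau^{e_2}\nu_{e_2}-1=-2\sum_tt|D\cdot e_2|\,\beta_0(tD)\,\Pi^{e_2}_\tau\,g_t.
\]
These kernels have $L^1$-norm $\ll\min(1,t/\tau)$, by the first kernel bound above and by (P2). So \eqref{eq:schur} applies with $(p,\kappa)=(5/4,1)$. We integrate it over $\tau>0$, and we use \eqref{eq:energy} and $\Psi_1\le\Psi_{5/4}$ to obtain \eqref{eq:fibre}.
\end{proof}

The two exponents in Lemma~\ref{lem:schur} are different. They can be reconciled because a high density at one scale remains visible at much larger scales.

\begin{lemma}\label{lem:improve}
We have $\cS_{5/4}\ll\cS_1$.
\end{lemma}

\begin{proof}
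Put $A_t(y):=\int_{\{R_t\ge y\}}R_t$. We claim that, for a large enough absolute constant $y_0$:
\begin{equation}\label{eq:spread}
A_t(4^iy_0)\ll A_{2^it}(2\overline R)\qquad(i\ge0).
\end{equation}
Let $t':=2^it$ and $E:=\{R_t\ge4^iy_0\}$, and let $E'$ be the $t'$-neighbourhood of $E$. By (P1), $R_t\le4^iR_{t'}$, so that $R_{t'}\ge y_0$ on $E$. By (P3), $R_{t'}\ge2\overline R$ on $E'$ if $y_0$ is large enough. Since $\mathbf 1_E\ll\Phi_{t'}\mathbf 1_{E'}$, and $\Phi_{t'}R_t\le4R_{t'}$ by (P1), we get:
\[
\int_ER_t\ll\int_{E'}\Phi_{t'}R_t\le4\int_{E'}R_{t'}\le4A_{t'}(2\overline R).
\]
This proves \eqref{eq:spread}. By \eqref{eq:gR}, we have $\Psi_{5/4}(g_t)\ll\Psi_1(g_t)+R_t^{5/4}\mathbf 1_{\{R_t\ge y_0\}}$. Therefore:
\[
\cS_{5/4}\ll\cS_1+\sum_{i\ge0}2^{i/2}\sum_tt\,A_t(4^iy_0)\ll\cS_1+\sum_{i\ge0}2^{-i/2}\sum_tt\,A_t(2\overline R),
\]
and we conclude by \eqref{eq:dense}.
\end{proof}

\subsection{The test function}

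It remains to bound $\cS_1$. The natural test function for Proposition~\ref{prop:hodge} is a smoothed version of $u$, but its Dirichlet integral is too large where the curve is dense. We therefore truncate its slope at each scale.

\begin{proposition}\label{prop:S1}
We have $\cS_1\ll h$.
\end{proposition}

\begin{proof}
Put $b_t:=g_t/(1+|g_t|)$. Then $|b_t|\le1$ and $b_t^2\le b_tg_t\asymp\Psi_1(g_t)$. Splitting $Y$ according to whether $R_t\ge2\overline R$, and using \eqref{eq:dense}, we get:
\begin{equation}\label{eq:B}
\mathcal B:=\sum_tt\int_Yb_t^2R_t\ll\cS_1.
\end{equation}
Fix an index $j$ and a finite set $\mathcal T\subseteq2^\Z$. Fix also a smooth function $\vartheta\colon\R^2\to[0,1]$, supported in $|r|\le1$ and equal to $1$ for $|r|\le1/2$. We define:
\[
w_t:=t\,\gamma_j(tD)\,b_t,\qquad w(r,\theta):=\sum_{t\in\mathcal T}\vartheta(r/t)\,w_t(\theta).
\]
Each $w_t$ is a real trigonometric polynomial on every copy of $G$. By (P4), for $\xi\in\{\xi_j,\eta_j\}$ and $0\le s\le t$:
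\begin{equation}\label{eq:wt}
|w_t|\ll t\,\Phi_t|b_t|,\qquad|\nabla w_t|\ll\Phi_t|b_t|,\qquad|w_t-\Pi_s^\xi w_t|\ll s\,\Phi_t|b_t|.
\end{equation}
For the last bound we use that $k\cdot\xi\neq0$ on the support of $\gamma_j$. Hence the symbols $\gamma_j(k)(1-e^{-x|k\cdot\xi|})/x$, for $0<x\le1$, are bounded in the Schwartz space.

\emph{The main term.} All our multipliers are real and even, hence self-adjoint. So \eqref{eq:symbol} gives:
\begin{equation}\label{eq:main}
\Bigl(\frac{\nu_{\eta_j}}{\omega(\eta_j)}-\frac{\nu_{\xi_j}}{\omega(\xi_j)}\Bigr)\bigl(w(0,\cdot)\bigr)=\sum_{t\in\mathcal T}t\int_Yb_t\,\chi_j(D)g_t.
\end{equation}

\emph{Passing from $\nu_\xi$ to $\lambda_\xi$.} Let $\xi\in\{\xi_j,\eta_j\}$. By the definition of $\nu_\xi$:
\[
\bigl|\lambda_\xi(w)-\nu_\xi(w(0,\cdot))\bigr|\le\sum_{t\in\mathcal T}\int\bigl|\vartheta(s\xi/t)\,w_t-\Pi^\xi_{|s|}w_t\bigr|\,d\lambda_\xi.
\]
Where $|s|>t$, the integrand is $\ll t$. Since $\sum_{t<|s|}t\le2|s|$, these ranges contribute $\ll h$ in total, by \eqref{eq:moment}. Where $|s|\le t$, we have $\vartheta(s\xi/t)=1$, and the integrand is $\ll|s|\,\Phi_t|b_t|$. Note that $(\Phi_t|b_t|)^2\le\Phi_t(b_t^2)$. By the Cauchy--Schwarz inequality, these ranges contribute at most a constant times:
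\[
\Bigl(\sum_t\int_{|s|\le t}\frac{s^2}t\,d\lambda_\xi\Bigr)^{1/2}\Bigl(\sum_tt\int_{|s|\le t}\Phi_t(b_t^2)\,d\lambda_\xi\Bigr)^{1/2}.
\]
The first factor is $\ll h^{1/2}$, by \eqref{eq:moment}. By (P3), the integral in the second factor is $\ll\nu_\xi(\Phi_t(b_t^2))\le\int_Yb_t^2R_t$. Hence:
\begin{equation}\label{eq:error}
\bigl|\lambda_\xi(w)-\nu_\xi(w(0,\cdot))\bigr|\ll h+\sqrt{h\mathcal B}.
\end{equation}

\emph{The Dirichlet integral.} For $r\ne0$, the bounds \eqref{eq:wt} and the Cauchy--Schwarz inequality give:
\[
|\nabla w|^2\ll\Bigl(\sum_{t\ge|r|}\Phi_t|b_t|\Bigr)^2\ll\sum_{t\ge|r|}\Bigl(\frac t{|r|}\Bigr)^{1/2}\Phi_t(b_t^2).
\]
By Lemma~\ref{lem:area}, the set $\{r=0\}$ is null for $\Delta U$. For each $t$, we apply the same lemma on the shells $2^{-i-1}t<|r|\le2^{-i}t$, with $i\ge0$. This yields:
\begin{equation}\label{eq:dirichlet}
\int|\nabla w|^2\,d(\Delta U)\ll\sum_t\sum_{i\ge0}2^{i/2}\cdot2^{-i}t\int_Yb_t^2R_t\ll\mathcal B.
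\end{equation}

\emph{Conclusion.} Proposition~\ref{prop:hodge}, together with \eqref{eq:round} and \eqref{eq:B}--\eqref{eq:dirichlet}, gives:
\[
\Bigl|\sum_{t\in\mathcal T}t\int_Yb_t\,\chi_j(D)g_t\Bigr|\ll h+\sqrt{h\cS_1}.
\]
We sum over the finitely many indices $j$, and we let $\mathcal T$ exhaust $2^\Z$. We obtain $\cS_1\ll h+\sqrt{h\cS_1}$. Since $\cS_1$ is finite, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
By \eqref{eq:fibre}, Lemma~\ref{lem:improve} and Proposition~\ref{prop:S1}, we have $\cE(P)\ll\cS_{5/4}\ll\cS_1\ll h$.
\end{proof}

\section{An arithmetic B\'ezout inequality without error term}

\subsection{From two variables to any number of variables}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
The energy is subadditive and the height is additive and non-negative. So Theorem~\ref{thm:curves} gives $\cE(P)\ll h(P)$ for every two-variable $P$ none of whose binomial factors involves $z_2$. This covers the case $n=2$.

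Let now $n\ge3$. For a row vector $a\in\Z^{n-1}$, put $A:=\bigl(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\bigr)$, so that $P_A=P(z_1^{a_1},\dots,z_1^{a_{n-1}},z_2)$. Assume that $\rho(A)>2\diam(P)^2$. Then $P_A$ and $P$ have the same coefficients. We claim that no binomial factor of $P_A$ involves $z_2$.

Otherwise, $P_A(x^q,cx^{q'})$ vanishes identically, for some integers $q\ge1$ and $q'$ and some $c\ne0$. Group the monomials $\zn^v$ of $P$ according to the value of $v\cdot(qa,q')$. The sum of each group vanishes at $(1,\dots,1,c)$. Consider the differences of exponents within a group. Suppose that two of them, say $v$ and $v'$, are linearly independent. Then $v$ (if $v_n=0$) or $v'_nv-v_nv'$ (if $v_n\ne0$) is a non-zero vector of $\ker A$, of norm at most $2\diam(P)^2$. This is impossible, so all these differences are multiples of a single primitive vector $v$. The sum of each group is then a monomial times a polynomial in $\zn^v$, which vanishes at $c^{v_n}$. Thus $\zn^v-c^{v_n}$ divides $P$, a contradiction.

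It follows that $\cE(P_A)\ll h(P_A)$. Let $\rho(A)\to\infty$. By \cite[Theorem~1.1]{BGMP}, we have $m(F_A)\to m(F)$ for every non-zero complex Laurent polynomial $F$. Hence $h(P_A)\to h(P)$. Moreover, the image of $\mu_1$ under $z\mapsto(z^{a_1},\dots,z^{a_{n-1}})$ converges weakly to $\mu_{n-1}$ \cite[Lemma~3.2]{BGMP}. By the lower semicontinuity noted in Section~\ref{not:energy}, we get $\cE(P)\le\liminf\cE(P_A)\ll h(P)$.
\end{proof}

\subsection{The inequality}

Let $P,Q\in K[\zn^{\pm1}]$ be coprime, of degrees $d,e\ge1$ in $z_n$. The Sylvester determinant shows that $\mathfrak c_{\Res(P,Q)}=\mathfrak c_P^e\,\mathfrak c_Q^d\,\mathfrak a(P,Q)$ for an integral ideal $\mathfrak a(P,Q)$.

\begin{theorem}\label{thm:bezout}
There is an absolute constant $C\ge1$ such that, whenever $P$ and $Q$ as above are binomial-free:
\[
h(\Res(P,Q))+\frac{\log N(\mathfrak a(P,Q))}{[K:\Q]}\le C\,\bigl(e\,h(P)+d\,h(Q)\bigr).
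\]
\end{theorem}

\begin{proof}
For almost every $x\in\T^{n-1}$, the resultant of $P^\sigma(x,\cdot)$ and $Q^\sigma(x,\cdot)$ is the value of $\Res(P,Q)^\sigma$ at $x$. We average \eqref{eq:res1} over $x$ and $\sigma$, and we subtract $\log N(\mathfrak c_P^e\mathfrak c_Q^d)/[K:\Q]$ from both sides. This bounds the left hand side of the theorem by:
\[
e\,h(P)+d\,h(Q)+O\bigl(e\,\cE(P)+d\,\cE(Q)\bigr).
\]
We conclude by Theorem~\ref{thm:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $K=\Q$, and add the non-negative number $\log N(\mathfrak c_P^e\mathfrak c_Q^d)$ to both sides of Theorem~\ref{thm:bezout}.
\end{proof}

\subsection{Congruences, lower bounds and small multiples}\label{sec:consequences}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
(1) We may assume that $q>M(P)M(Q)$. Then $q$ divides no vertex coefficient of $P$ or $Q$, and so $N_P=N_Q$. After permuting the variables, $P$ and $Q$ have the same degree $d\ge1$ in $z_n$. In the Sylvester matrix, subtract the rows of $P$ from those of $Q$. This shows that $q^d$ divides the non-zero polynomial $\Res(P,Q)$. So Theorem~\ref{thm:intro} gives $d\log q\le Cd\,(m(P)+m(Q))$.

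(2) We may assume that $P$ is a polynomial of positive degree in $z_n$, with non-zero constant term. If $P$ is a polynomial in $z_n^2$, we replace $z_n^2$ by $z_n$. This preserves irreducibility, the dimension of $N_P$ and the Mahler measure. After finitely many steps, $Q:=P(z_1,\dots,z_{n-1},-z_n)$ is coprime to $P$. Since $P\equiv Q\pmod 2$, part (1) gives $2\le M(P)^{2C}$.

(3) For $N\ge1$, consider the lattice spanned by the polynomials $\zn^vP$, where $0\le v_1,\dots,v_{n-1}<N$ and $0\le v_n<d$. It has rank $r:=dN^{n-1}$. Its Gram matrix $\Gamma_N$, for the $\ell^2$-norm on coefficients, is a block Toeplitz matrix with polynomial symbol $T(x):=T(P(x,\cdot))$. Comparing traces of powers shows that the spectral distribution of $\Gamma_N$ converges to that of $T(x)$, which is Szeg\H o's limit theorem. Applying this to $\log(\cdot+\varepsilon)$, and letting $\varepsilon\to0$, we get:
\[
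\limsup_{N\to\infty}\frac{\log\det\Gamma_N}{r}\le\frac1d\int_{\T^{n-1}}\log\det T(x)\,d\mu_{n-1}(x).
\]
By \eqref{eq:toeplitz}, Theorem~\ref{thm:energy} and part (2), the right hand side is $\ll m(P)$. By Vaaler's theorem \cite{Vaa}, every $r$-dimensional central section of a cube $[-1,1]^k$ has volume at least $2^r$. So Minkowski's theorem gives a non-zero lattice vector whose coefficients have modulus at most $(\det\Gamma_N)^{1/(2r)}$. It remains to take $N$ large.
\end{proof}

\section{Discussion of the results}\label{sec:discussion}

\subsection{Some examples}

The shape of Theorem~\ref{thm:intro} cannot be improved. Take $P=z_2^d-a(1+z_1)$ and $Q=b(1+z_1)z_2^e-1$, with $d,e$ coprime and integers $a,b\ge2$. Their resultant is $\pm(a^eb^d(1+z_1)^{d+e}-1)$. Its Mahler measure is at least $e\log a+d\log b$, whereas $m(P)\le\log(2a)$ and $m(Q)\le\log(2b)$.

Both polynomials have to be binomial-free. Take $P=1+z_1(1+z_2+\dots+z_2^d)$ and $Q=z_2-1$. Then $m(Q)=0$ and $m(P)=m(PQ)\le\log4$, but $m(\Res(P,Q))=\log(d+1)$.

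Finally, Theorem~\ref{thm:energy} is not a purely analytic statement. For small $\varepsilon\ne0$, the complex polynomial $(1-z_1)(1-z_2)^d+\varepsilon$ is irreducible, and its vertex coefficients have modulus close to $1$. As $\varepsilon\to0$, its Mahler measure tends to zero, while the mean energy of its fibres stays $\gg d$.

\subsection{Perspectives}

The energy measures the distribution of the roots on average. It does not exclude pairs of extremely close roots, so we obtain no lower bound for discriminants. It would be interesting to know whether every irreducible $P\in\Z[\zn^{\pm1}]$ with $\dim N_P\ge2$ satisfies $m(\operatorname{Disc}_{z_n}P)\ge d\log d-O(d\,m(P))$.

The main question left open is whether such a polynomial, multiplied by suitable cyclotomic factors, has length bounded in terms of $m(P)$ alone. By Smyth's theorem \cite{Smy}, every limit of Mahler measures of such polynomials would then be a Mahler measure, as Boyd's conjecture predicts. Theorem~\ref{thm:intro} shows that their resultants behave as \eqref{eq:Hadamard} suggests, but our method does not bound the length.

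\end{document}
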